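\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}

\begin{document}

\title{Finite-time blow-up of axisymmetric, single-signed vorticity\\ and the sharp regularity threshold in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study axisymmetric, swirl-free Euler flows in $\R^d$, $d\ge3$, with compactly supported vorticity of one sign. Lim proved that they are global in every dimension when $r^{-(d-2)}\omega$ is bounded, and the known singular swirl-free flows are odd in the axial variable. We show that vorticity of one sign can blow up in finite time, in every dimension including $d=3$, and we find the exact regularity that prevents this. All such flows of class $C^{1,\alpha}$ are global if and only if $\alpha\ge1-2/d$. For $s>1+d/2$, all such flows of class $H^s$ are global if and only if $s\ge(d+3)/2-2/d$. In the construction, a confinement argument for nonnegative vorticity takes the place of the plane of symmetry.
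\end{abstract}

\section{Introduction}

\subsection{Axisymmetric, swirl-free Euler equations}

Let $d\ge3$ and $k:=d-2$. We study solutions of
\begin{equation}\label{euler}
\partial_tu+(u\cdot\nabla)u+\nabla P=0,\qquad \nabla\cdot u=0\qquad\text{in }\R^d
\end{equation}
of the form $u=u^r(r,z)e^r+u^z(r,z)e^z$, where $r$ is the distance to the $z$-axis. The scalar vorticity and the relative vorticity are
\[
\omega:=\partial_ru^z-\partial_zu^r,\qquad \xi:=r^{-k}\omega,\qquad\text{and}\qquad \partial_t\xi+u\cdot\nabla\xi=0 .
\]
On the half plane $\Pi:=\{(r,z):r>0\}$, the flow preserves the volume $r^k\,dr\,dz$ and transports the measure $\omega\,dr\,dz$. The reflection $z\mapsto-z$ reverses the sign of $\omega$, so single-signed vorticity may be taken nonnegative.

Equation \eqref{euler} is locally well-posed in $C^{1,\alpha}\cap L^2$ for $0<\alpha<1$, and in $H^s$ for $s>1+d/2$. In both classes the lifespan $T_{\max}$ can be finite only if $\int_0^{T_{\max}}\|\omega\|_{L^\infty}dt=\infty$. This is the BKM criterion \cite{BKM,KP,BCD}.

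\subsection{Main result}

Set
\[
\alpha_d:=1-\frac2d,\qquad s_d:=\frac{d+3}2-\frac2d .
\]

\begin{thm}\label{blow}
Let $d\ge3$, $0<\alpha<\alpha_d$ and $0\le s<s_d$. There are an axisymmetric, swirl-free, divergence-free $u_0\in C^{1,\alpha}\cap H^s(\R^d)$ with nonnegative, compactly supported vorticity, and constants $c,T>0$, such that
\[
\|\omega(t)\|_{L^\infty}\ge\frac c{T-t}\qquad\text{for }0\le t<\min\{T,T_{\max}\}.
\]
In particular $T_{\max}\le T$.
\end{thm}

Neither exponent can be improved.

\begin{thm}\label{glob}
Let $d\ge3$, and let $u_0\in C^{1,\gamma}\cap L^2(\R^d)$, $0<\gamma<1$, be axisymmetric, swirl-free and divergence-free, with single-signed, compactly supported vorticity. If $\xi_0\in L^{d/k,\infty}(\R^d)$, then $T_{\max}=\infty$. The condition on $\xi_0$ holds if $\gamma\ge\alpha_d$. It also holds if $u_0\in H^s$ with $s>1+d/2$ and $s\ge s_d$.
\end{thm}

\begin{cor}
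Among axisymmetric, swirl-free data with single-signed, compactly supported vorticity,
\begin{enumerate}
\item[(a)] all data in $C^{1,\alpha}\cap L^2$ give global solutions if and only if $\alpha\ge\alpha_d$;
\item[(b)] for $s>1+d/2$, all data in $H^s$ give global solutions if and only if $s\ge s_d$.
\end{enumerate}
\end{cor}

\begin{rmk}
Lim's theorem \cite[Thm.~1.1]{Lim} concerns such data in $H^s$, $s>1+d/2$, and assumes $\xi_0\in L^\infty$. We have $s_d>1+d/2$ exactly when $d\ge5$. Hence global regularity holds without that assumption when $d\le4$ or $s\ge s_d$, in particular for all smooth data, and it fails without it in every other case.
\end{rmk}

\begin{rmk}
The datum in Theorem \ref{blow} comes from a fixed point argument. We do not claim that the blow-up is stable or self-similar, and we do not treat smooth sign-changing data.
\end{rmk}

\subsection{Literature review and key ideas}

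\noindent\textbf{Global regularity.} The case $d=3$ goes back to Ukhovskii--Yudovich \cite{UY}; see also Danchin \cite{Dan}. For $d\ge4$, smoothness no longer makes $\xi$ bounded \cite{DE,MT}. For bounded $\xi_0$, global regularity is known for $d\le6$ \cite{CJL,LJ}, and in all dimensions under the sign condition \cite{Lim}. Shao--Wei--Zhang \cite{SWZ} reached the condition $\xi_0\in L^{d/k,\infty}$ and the exponent $\alpha_d$, in $\R^d$ for $d\le6$ and in a periodic cylinder for all $d$, with no sign condition. Theorem \ref{glob} joins an estimate of their type near the axis to Lim's use of the impulse away from it. Our main contribution is Theorem \ref{blow}.

\medskip
\noindent\textbf{Blow-up with odd symmetry.} Elgindi \cite{E} constructed singular swirl-free flows in $\R^3$ for small $\alpha$, and C\'ordoba--Mart\'inez-Zoroa--Zheng \cite{CMZ} gave a multiscale construction. The threshold $\alpha_d$ was predicted numerically by Hou--Zhang \cite{HZ}. The whole range $\alpha<1/3$ in $\R^3$ was obtained by Shkoller \cite{S}, Chen \cite{Ch} and Bang--Cheskidov \cite{BC}. The closest result to ours is that of Shao--Wei--Zhang--Zhang \cite{SWZZ}, which covers $\alpha<\alpha_d$ in all dimensions. The smooth blow-up announced in \cite{OA} is not axisymmetric.

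To our knowledge, all earlier singular flows in our symmetry class have vorticity odd in $z$, so that they describe a head-on collision. Oddness fixes a stagnation point, makes $\{z=0\}$ an impenetrable wall, and lets the two halves of the fluid contribute to the strain with the same sign. With one sign all three features are lost. The vorticity propels itself along the axis, and any part of it that overtakes the would-be singular point weakens the strain there.

\medskip
\noindent\textbf{The construction.} We follow one particle on the axis and keep vorticity of size $\eps|x|^{-\eps}$ in a cone behind it, over a growing range of scales. The leading part of the velocity is then a linear strain of rate $|x|^{-\eps}$, as in \cite{KS,E,Ch}. Such a strain preserves $r^{d-1}z$. A particle starting at $(r_0,1)$ therefore meets the diagonal at $r=r_0^{1/d}$, with its vorticity multiplied by $r_0^{-k(d-1)/d}\cdot r_0^{k(d-1)/d}(r_0^{(d-1)/d}/r_0)^k$ once the invariant is used in the form $r^d=r_0^{d-1}$, that is, at $r=r_0^{(d-1)/d}$ and by the factor $r_0^{-\alpha_d}$. We give each particle the initial vorticity it needs in order to arrive with the desired amplitude. This makes the datum depend on the future flow, and we close the loop with Schauder's theorem. Data determined from a later time appear in \cite{CMZ}, and a Schauder argument with vorticity prescribed on a transversal curve appears in \cite{SWZZ}.

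\medskip
\noindent\textbf{Confinement in place of a wall.} Particles that have left the cone are strongly stretched, and we have no useful pointwise bound on their velocity. We nevertheless show that they cannot get far ahead. The tool is the symmetrization behind \cite{De} and the confinement results \cite{M,ISG,MM,Lim}. The symmetrized term is quadratic in the mass that has crossed a barrier, so a De Giorgi iteration shows that no mass crosses a slightly larger barrier. Confinement without a bound on the amplitude was obtained in the plane by Cao--Fan--Wang \cite{CFW}, using high moments.

\medskip
Section \ref{s2} recalls the Biot--Savart law and proves Theorem \ref{glob}. Section \ref{s3} defines the data, states the key proposition and proves the lemmas it needs. Section \ref{s4} proves that proposition and Theorem \ref{blow}.

\section{Global regularity at and above the threshold for any $d\ge3$}\label{s2}

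\subsection{The explicit form of $u$}

Write $x=(r,z)$ and $y=(\bar r,\bar z)$ for points of $\Pi$, and $dy=d\bar r\,d\bar z$. We regard functions of $x$ as functions of $X=(X',z)\in\R^{d+1}\times\R$ with $|X'|=r$. The Biot--Savart law then reads
\begin{equation}\label{BS}
(u^r,u^z)=\big(r\partial_z\Phi,\,-(k+1)\Phi-r\partial_r\Phi\big),\qquad
\Phi=(-\Delta_{\R^{d+2}})^{-1}\frac\omega r=c_d\int\frac{(\omega/\bar r)(Y)}{|X-Y|^d}\,dY .
\end{equation}
After integration over the angles, $(\omega/\bar r)\,dY$ is a constant multiple of $\bar r^{k+1}\omega\,dy$. Also $|X-Y|\ge|x-y|$.

Equivalently $u(x)=\int_\Pi\cK(x,y)\omega(y)\,dy$, where $\cK$ is homogeneous of degree $-1$. It is obtained from the Green function of the planar elliptic operator $\nabla\cdot(r^{-k}\nabla)$, so on compact subsets of $\Pi$ it has the usual expansion
\begin{equation}\label{kernel}
\cK(x,y)=\cK_0(x-y)+O\big(1+|\log|x-y||\big),\qquad \cK_0(x):=\frac{x^\perp}{2\pi|x|^2}.
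\end{equation}

\begin{lem}
For $x\in\Pi$ and $\ell\ge r/2$,
\begin{equation}\label{ur}
\frac{|u^r(x)|}r\lesssim_d\int_{|x-y|\le\ell}\frac{|\omega(y)|\,dy}{|x-y|(r+|x-y|)}+\|\xi\|_{L^1\cap L^{d/k,\infty}(\R^d)}\log(2+1/\ell).
\end{equation}
\end{lem}

\begin{proof}
We have $|X-Y|^2=|x-y|^2+2r\bar r(1-\cos\vartheta)$. Integrating $|X-Y|^{-d-1}$ against $\sin^{d-1}\vartheta\,d\vartheta$ gives
\[
|\partial_z\Phi(x)|\lesssim_d\int_\Pi\frac{\bar r^{k+1}|\omega(y)|\,dy}{|x-y|(r+|x-y|)^d}.
\]
Since $\bar r\le r+|x-y|$, the region $|x-y|\le\ell$ gives the first term of \eqref{ur}. The rest is at most a constant times $\int|\xi|(\ell+|y-(0,z)|)^{-2}\bar r^kdy$. The integral of $|\xi|$ over a ball of radius $\ell'$ in $\R^d$ is $\lesssim_d\|\xi\|_{L^1\cap L^{d/k,\infty}}\min\{1,\ell'^2\}$, and we sum over dyadic $\ell'$.
\end{proof}

\subsection{Proof of Theorem \ref{glob}}

Here constants may depend on $u_0$. The vorticity vanishes on the axis by symmetry, so $0\le\omega_0\le Cr^\gamma$. Put $A(t)=e^{Nt}$ and $\ell(t)=e^{-kA(t)/\gamma}$. We claim that for large $N$,
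\begin{equation}\label{tube}
|u^r(t,x)|\le A'(t)\,r\qquad\text{for }r\le\ell(t),\ t<T_{\max}.
\end{equation}
Suppose this holds before time $t$. A particle with initial radius $r_0\le\ell(t)e^{-A(t)}$ has then stayed in the tube, and satisfies $r\le r_0e^{A(t)}$. All other particles have $r_0>\ell(t)e^{-A(t)}$. So every particle with $r\le2\ell(t)$ at time $t$ has $r/r_0\le2e^{A(t)}$, and
\[
\omega=\omega_0\,(r/r_0)^k\le Cr^\gamma e^{kA(t)}\qquad\text{for }r\le2\ell(t).
\]
The norms of $\xi$ are conserved. For $r\le\ell(t)$, \eqref{ur} thus gives $|u^r|/r\le C\ell^\gamma e^{kA}+CA\le C_1A$, with $C_1$ independent of $N$. Taking $N>C_1$, we get \eqref{tube} by continuity.

Suppose $T_{\max}<\infty$. Particles with $r\ge\ell(t)/2$ have $r_0\ge\ell(t)e^{-A(t)}/2$, so $\xi$ is uniformly bounded on that region. For $r\ge\ell(t)$, apply \eqref{ur} with $\ell=r/2$. On the disc $|x-y|\le r/2$ we have $\omega\le Cr^k$. Also $\int\omega\,dy\le Cr^{-k-1}$ there, because the impulse $\int_\Pi r^{k+1}\omega$ is conserved and $\omega\ge0$. As in \cite[Sec.~2]{Lim}, the first term of \eqref{ur} is then at most $Cr^{-1}(r^k\,r^{-k-1})^{1/2}$. So $u^r/r$ is bounded on $[0,T_{\max})\times\Pi$. Then so is $\omega$, which contradicts the BKM criterion.

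It remains to check the condition on $\xi_0$. If $|\omega_0|\le g(z)r^{k/d}$ with $g\in L^{d/k}(\R)$, then $|\xi_0|\le g\,r^{-(d-1)k/d}$ and $|\{|\xi_0|>\lambda\}|\le C\lambda^{-d/k}$. This covers $\gamma\ge\alpha_d$. In the Sobolev case we may lower $s$ so that $\nu:=s-(d+1)/2$ lies in $(1/2,1)$, with $\nu\ge k/d$. The embedding $H^{s-1}(\R^{d-1})\subset C^\nu$ on horizontal slices gives $|\omega_0|\le g(z)r^\nu$ with compactly supported $g\in L^2$. This suffices for $d\ge4$, where $d/k\le2$. For $d=3$ we use $|\omega_0|\le C\min\{1,gr^{1/2}\}\le Cg^{2/3}r^{1/3}$. \qed

\section{Concentration of a single-signed vorticity for any $d\ge3$}\label{s3}

\subsection{Initial data adapted to a given flow}

Fix $0<\beta<k/d$. We use three large constants $B,L,K$, chosen in this order in terms of $d$ and $\beta$, and then a small $\eps>0$. The constants $c,C$ depend only on $d,\beta$. The constants $c_*,C_*$ may also depend on $B,L,K$. Put
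\[
T:=\eps^{-2},\qquad R:=T^{1/\eps},\qquad\rho(t):=(1-t/T)^{1/\eps},
\]
and, for $\ell>0$,
\[
\sigma(t,\ell):=(\ell+\rho(t))^{-\eps}+\frac1T,\qquad
\Lambda(t,\ell):=\eps\,\sigma(t,\ell)\Big(\frac\ell{\ell+\rho(t)}\Big)^{1/2}.
\]
These will measure the strain and the vorticity at scale $\ell$. Both are nondecreasing in $t$. Replacing $\ell$ by $\ell'\le\ell$ increases them by a factor of at most $(\ell/\ell')^\eps$. We work on $[0,T']$ for a fixed $T'<T$, and none of the constants above depends on $T'$.

Define
\[
\hat r:=e^{t/T}r,\qquad\hat z:=e^{-(k+1)t/T}z,\qquad\text{and, for }z>0,\qquad p:=\log\hat r,\quad q:=\log\hat z,\quad\theta:=p-q.
\]
The bounded factors in $\hat r,\hat z$ add an artificial strain $1/T$, which lets us treat the largest scales like the others. Let
\[
\cC:=\{\theta<4\},\qquad\delta:=\min\{1,4-\theta\},\qquad\mathbf e:=(1,-k-1).
\]
The symbol $\partial^j$ denotes any derivative of order $j$ in $(p,q)$. A field $V=(V^1,V^2)$ in $\mathcal X:=C([0,T'];C_b^d(\cC;\R^2))$ is called \emph{admissible} if, with $\sigma=\sigma(t,e^q)$,
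\begin{equation}\label{adm}
\sigma/K\le V^1\le K\sigma,\qquad|V^2+(k+1)V^1|\le\sqrt\eps\,\sigma,\qquad|\partial^jV|\le\sqrt\eps\,\sigma\delta^{-j}\quad(1\le j\le d).
\end{equation}
Let $Y_{\tau,t}$ be its flow in the variables $(p,q)$ from time $t$ to time $\tau$. Along trajectories $\dot\theta\ge V^1>0$, so backward trajectories stay in $\cC$.

The target size of the relative vorticity, and its rate of change along trajectories, are
\[
f:=\eps\,(e^q+\rho(t))^{-k-\eps}e^{-(k-\beta)\theta},\qquad E:=(\partial_t+V\cdot\nabla_{p,q})\log f .
\]
Fix a smooth $\chi:\R\to[0,1]$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Set
\[
h_+(t):=\exp\int_t^{T'}\big(\chi(\theta)E\big)(\tau,Y_{\tau,t})\,d\tau,\qquad
\chi_0:=\chi(\theta-2)\,\chi(q-\log R)\,\chi(\log\eta-p).
\]
The integral stops when $\theta$ reaches $1$. The number $\eta>0$ is small, depending on $T'$ and $\eps$ but not on $V$. The datum associated with $V$ is
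\begin{equation}\label{data}
\xi_0:=\chi_0\,f(0)\,h_+(0)\ge0,
\end{equation}
extended by zero outside $\cC$. It is supported in a compact subset of $\Pi$ that does not depend on $V$. Let $\xi^V(t):=\xi_0\circ Y_{0,t}$ on $\cC$.

\begin{lem}\label{ldata}
For admissible $V$ and $0\le j\le d$, we have $|\partial^j\xi_0|\le Cf(0)$. On $[0,T']\times\cC$,
\begin{equation}\label{upper}
\xi^V\le Cf,\qquad|\partial^j(r^k\xi^V)|\le C\Lambda(t,e^q)\,e^{\beta\theta/2}\delta^{-j}.
\end{equation}
Moreover,
\begin{equation}\label{lower}
r^k\xi^V\ge c\,\eps\,\hat z^{-\eps}\qquad\text{if }0\le\theta\le1\text{ and }\rho(t)\le\hat z\le Re^{-1/\eps}.
\end{equation}
\end{lem}

\begin{proof}
Write $a=V^1$ and $\kappa=K\sqrt\eps$. Since $\rho'=-\eps\rho^{1-\eps}$, the function $\partial_t\log f$ and its derivatives are $O(\eps\sigma)$. The spatial derivatives of $\log f$ are bounded. Hence
\begin{equation}\label{E}
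|\partial^jE|\le Ca\delta^{-j},\qquad E\le a\big[k(k+1)-(k-\beta)d+C\kappa\big]=-a\,[k-\beta d-C\kappa]\le-ca .
\end{equation}
This is the step that uses $\beta<\alpha_d$.

We next bound the flow. For a piece of trajectory between times $\tau$ and $t$, let $A$ be the integral of $a$ over it. If $\theta\le3$ on it, Gronwall's inequality gives $|\partial^jY_{\tau,t}|\le Ce^{C\kappa A}$ for $1\le j\le d$, in both time directions. For any backward piece in $\cC$ we claim
\begin{equation}\label{flow}
|\partial^jY_{\tau,t}|\le Ce^{C\kappa A}\,\delta(\tau)\,\delta(t)^{-j}\qquad(\tau\le t,\ 1\le j\le d),
\end{equation}
with $\delta$ evaluated along the trajectory. By composition it suffices to treat a piece in $3\le\theta<4$. There $|\nabla V|\le C\kappa a/\delta$ and $-\dot\delta\ge a$. So the linearized flow from $\tau'$ back to $\tau$ has norm at most $(\delta(\tau)/\delta(\tau'))^{1/2}$, which settles $j=1$. For $j\ge2$, the source in the equation for $\partial^jY$ is at most $Ca\delta(t)^{-j}$ by induction, and
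$\int_\tau^ta\,(\delta(\tau)/\delta(\tau'))^{1/2}d\tau'\le2\delta(\tau)$. This proves \eqref{flow}.

By the definition of $E$,
\[
\xi^V=f\,h_+\,h_-\cdot(\chi_0\circ Y_{0,t}),\qquad h_-:=\exp\Big(-\int_0^t\big((1-\chi(\theta))E\big)(\tau,Y_{\tau,t})\,d\tau\Big).
\]
We estimate the factors. Let $A_+$ be the integral of $a$ along the forward trajectory, until $\theta=1$ or $\tau=T'$. By \eqref{E}, $h_+\le Ce^{-cA_+}$ and $|\partial^j\log h_+|\le CA_+e^{C\kappa A_+}$. As $\kappa$ is small, $|\partial^jh_+|\le C$. Also $h_+\ge c$ for $\theta\ge0$. The integral defining $h_-$ involves only $0\le\theta<4$, where $A\le4$. So $h_-\ge1$ and $|\partial^jh_-|\le C\delta^{-j}$.

The first factor of $\chi_0$ differs from $1$ only on trajectories starting in $\theta\ge2$, and these have $A\le2$. The second differs from $1$ only on trajectories starting in $q\ge\log R$. Since $\sigma\le C/T$ for $q\ge\log R-1/\eps$, these satisfy $A\le CK$ and $q\ge\log R-CK>\log R-1/\eps$ throughout. By \eqref{flow}, the derivatives of both transported factors are at most $C\delta^{-j}$.

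For the third factor, let $M$ denote constants depending on $\eps$ and $T'$ but not on $\eta$ or $V$. The transported factor differs from $1$ only where $\hat r\le M\eta$, and its derivatives are at most $M\delta^{-j}$. On the other hand,
\[
r^kf\simeq\eps(e^q+\rho)^{-\eps}\Big(\frac{e^q}{e^q+\rho}\Big)^ke^{\beta\theta}\le C\Lambda e^{\beta\theta/2}\min\{1,(\hat r/\rho)^{\beta/2}\}.
\]
For small $\eta$ the last factor absorbs $M$, and $\chi_0\circ Y_{0,t}=1$ on the set in \eqref{lower}. All the assertions follow.
\end{proof}

Let $u$ be the Euler solution with datum \eqref{data}. It is global by \cite{Lim} or Theorem \ref{glob}. Its vorticity is $C^d$ and stays in a compact subset of $\Pi$ for $t\le T'$. From now on \emph{we measure $z$ from the axis particle that starts at the origin}. The velocity in this frame is $v=u-u(t,0)$, and in the variables $(p,q)$ it is
\[
U:=\Big(\frac{v^r}r,\frac{v^z}z\Big)+\frac{\mathbf e}T .
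\]
The following proposition says that $U$ satisfies \eqref{adm} with room to spare, as long as it has agreed with $V$.

\begin{prop}\label{key}
Let $V$ be admissible and $0\le t_1\le T'$. Suppose that $U=V$ on $[0,t_1)\times\cC$, which is no condition if $t_1=0$. Then at time $t_1$, on $\cC$,
\[
c\sigma\le U^1\le C\sigma,\qquad|U^2+(k+1)U^1|\le C_*\eps\sigma,\qquad|\partial^jU|\le C_*\eps\sigma\delta^{-j}\quad(1\le j\le d).
\]
\end{prop}

We prove it in Section \ref{s4}, after the lemmas below.

\subsection{Some technical lemmas}\label{tech}

Throughout this subsection we work on an interval $[0,t_2]$ on which $U=V$ in $\cC$, and on which
\begin{equation}\label{boot}
\int_{|y|\le\ell}\omega\,dy\le B\Lambda(t,\ell)\ell^2\quad\text{for all }\ell>0,\qquad\qquad\omega=0\quad\text{where }\hat z<-\hat r .
\end{equation}
Then $\xi=\xi^V$ in $\cC$, so Lemma \ref{ldata} describes $\omega$ there. We often omit $t$ from the notation. Define the strain at scale $\ell$ by
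\[
S(\ell):=\frac1T+c_d'\int_{|y|>\ell}\frac{\bar r^{k+1}\bar z}{|y|^{k+4}}\,\omega(y)\,dy .
\]
Here $c_d'>0$ is chosen so that the last term is the contribution of $\{|y|>\ell\}$ to $\partial_z\Phi(0)$. Let
\[
v_\ell:=(S(\ell)-1/T)\,(r,-(k+1)z).
\]
Motion with velocity $v_\ell$ means $\frac d{dt}\hat r=S(\ell)\hat r$ and $\frac d{dt}\hat z=-(k+1)S(\ell)\hat z$.

Put $N_x:=\{y\in\Pi:|y-x|\le c_0|x|\}$. We take $c_0=c_0(d)<1/2$ so small that $\bar r\ge r/2$ on $N_x$ when $|\hat z|\le2\hat r$ at $x$, that $N_x\subset\cC$ when $\theta(x)=0$, and that $N_x\subset\{\theta<5\}$ when $x\in\cC$.

The first lemma separates the strain from the local velocity.

\begin{lem}\label{lfar}
Let $x\in\Pi$ and $\ell=|x|$. Let $\Psi:=\Phi-\Phi(0)-(S(\ell)-1/T)z$, and let $\Phi_x$ be the potential of $\omega1_{N_x}$. Within distance $c_0\ell/2$ of $x$,
\begin{equation}\label{far}
\ell^{-1}|\Psi-\Phi_x|+|\nabla(\Psi-\Phi_x)|\le C_*\eps\sigma(\ell).
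\end{equation}
This estimate uses only \eqref{boot}. Furthermore,
\begin{equation}\label{Sb}
S(\ell)\ge c_*\sigma(\ell),\qquad|S(\ell')-S(\ell)|\le C_*\eps\sigma(\ell)(\ell/\ell')^{1/4}\quad\text{for }\ell'\le C\ell .
\end{equation}
\end{lem}

\begin{proof}
For $|y|>4\ell$, expand the kernel at the origin. The constant and linear terms have been subtracted in $\Psi$; the linear terms in $X'$ vanish by symmetry. The remainder contributes at most $C\ell\int_{|y|>4\ell}|y|^{-3}\omega$ to the left side of \eqref{far}. The region $|y|\le4\ell$ contributes at most $C\ell^{-1}\int_{|y|\le4\ell}|y|^{-1}\omega$. By \eqref{boot} and dyadic summation, both are at most $CB\eps\sigma(\ell)$.

The second bound in \eqref{Sb} also follows from \eqref{boot} by dyadic summation. For the first, note that \eqref{BS} and \eqref{far} give
\begin{equation}\label{dec}
v(x)=v_{|x|}(x)+\int_{N_x}\cK(x,y)\omega(y)\,dy+O(C_*\eps\sigma|x|).
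\end{equation}
Choose $x$ with $\theta=0$. Then $\omega\le C\eps\sigma$ on $N_x$, so $|U^1(x)-S(\ell)|\le C_*\eps\sigma$. Finally $U^1=V^1\ge c\sigma(\ell)/K$.
\end{proof}

Call a particle with $\xi>0$ \emph{released} once it lies outside $\{z>0,\ \theta<1\}$. It then stays released. At its release time $\tau$, which may be $0$, it has $1\le\theta\le3$. Define its \emph{size} as $b:=\hat z(\tau)+\rho(\tau)$. By \eqref{upper}, a particle released by time $t$ satisfies
\begin{equation}\label{size}
\xi\le C\eps\,b^{-k-\eps},\qquad b\ge\rho(t).
\end{equation}
The second lemma shows that the logarithm in \eqref{kernel}, which is the self-propulsion of thin rings, is negligible.

\begin{lem}\label{lplanar}
At points with $|\hat z|\le2\hat r$,
\[
\Big|v(x)-v_{|x|}(x)-\int_{N_x}\cK_0(x-y)\omega(y)\,dy\Big|\le\sqrt\eps\,\sigma(|x|)\,|x| .
\]
\end{lem}

\begin{proof}
Put $\ell=|x|$ and $\sigma=\sigma(\ell)$. By \eqref{kernel} and \eqref{dec}, it suffices to show that
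\begin{equation}\label{log}
\int_{N_x}\log\frac\ell{|x-y|}\,\omega\,dy\le C_*\eps\log(1/\eps)\,\sigma\ell^2 .
\end{equation}
Unreleased particles in $N_x$ have $\omega\le C\eps\sigma$. If $\ell\le\rho(t)$, the released ones do too, by \eqref{size}. So assume $\ell>\rho(t)$, in which case $\ell^{-\eps}\le C\sigma$.

Particles of size at least $\eps^2\ell$ have $\omega\le\eps^{-C}\sigma$ in $N_x$, and total mass at most $C_*\eps\sigma\ell^2$. Splitting the integral at $|x-y|=\eps^{C'}\ell$ with $C'$ large, we see that they obey \eqref{log}.

The particles of size at most $b$ have total volume at most $CKTb^d$. Indeed, those released at time $0$ have volume at most $Cb^d$. The others cross $\{\theta=1,\ \hat z\le b\}$, where the volume flux is at most $CK(b^{-\eps}+1/T)b^d$. They do so while $\rho(\tau)\le b$, which lasts for a time at most $T\min\{1,b^\eps\}$.

Hence the particles in $N_x$ with size in $[b/2,b]$ occupy an area at most $CKT(b/\ell)^d\ell^2$. They have $\omega\le C\eps\sigma(\ell/b)^{k+\eps}$. For $b\le\eps^2\ell$, rearrangement bounds their contribution to \eqref{log} by
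\[
C_*\eps\sigma\ell^2\,T\,(b/\ell)^{2-\eps}\log(\ell/b)\le C_*\eps\sigma\ell^2\,Tb/\ell .
\]
The sum over dyadic $b\le\eps^2\ell$ is at most $C_*\eps\sigma\ell^2$.
\end{proof}

The remaining singular integral will be handled by symmetrization. For a compactly supported bounded density $\mu\ge0$ and a function $g$ with Lipschitz gradient,
\begin{equation}\label{sym}
\Big|\int\nabla g\cdot(\cK_0*\mu)\,\mu\Big|=\frac12\Big|\iint(\nabla g(x)-\nabla g(y))\cdot\cK_0(x-y)\,\mu(x)\mu(y)\Big|\le\operatorname{Lip}(\nabla g)\Big(\int\mu\Big)^2 .
\end{equation}
The third lemma is the confinement statement that replaces the wall.

\begin{lem}\label{lwall}
Let $L>5e^5$. Then $\omega=0$ where $\hat z<-5\hat r/L$, and $\omega(x)\le C\eps\sigma(|x|)$ where $\theta<5$.
\end{lem}

\begin{proof}
Fix $b>0$ and a sign. Write $\sigma=\sigma(t,b)$ and
\[
H:=\pm\frac{\hat z}b-\Big(\frac{\hat r}{Lb}\Big)^2-2 .
\]
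For the minus sign let $\mu=\omega$. For the plus sign let $\mu$ be the part of $\omega$ carried by released particles of size at most $b$; these are released in $\{H<-1\}$. In both cases, $\mu$ is transported in $\{H>-1\}$ and vanishes there initially.

On $\{\mu>0,\ H>-1\}$ we have $|\hat z|\le\hat r$, by \eqref{boot} or by the definition of release. Therefore
\[
b\le|\hat z|\le\hat r\le L^2b
\]
on this set. On any ball $|x|\le C_*b$ we have $|H|+b|\nabla H|+b^2|\nabla^2H|\le C_*$, and the mass of $\omega$ is at most $C_*\eps\sigma b^2$.

Let $x\in\{\mu>0,\ H>0\}$. On $N_x$ we have $\omega-\mu\le C_*\eps\sigma$, by \eqref{upper} and \eqref{size}. Mass in such a ball at distance at least $c_*b$ from $x$ induces a velocity at most $C_*\eps\sigma b$. Also $(\partial_t+v_{|x|}\cdot\nabla)H\le-S(|x|)$. With $D_t=\partial_t+v\cdot\nabla$, Lemma \ref{lplanar} and \eqref{Sb} give
\begin{equation}\label{drift}
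D_tH(x)\le-c_*\sigma+\nabla H(x)\cdot\big(\cK_0*(\mu1_{\{H>-1\}})\big)(x).
\end{equation}

For $j\ge-1$ set
\[
\lambda_j:=1-2^{-j},\qquad m_j:=\sup_{t\le t_2}\frac1{\sigma b^2}\int_{H>\lambda_j}\mu .
\]
We prove by induction that $m_j\le\sqrt\eps\,8^{-j}$. This holds for $j=-1,0$, since $m_j\le C_*\eps$. Assume it up to some $j\ge0$, and let $g=(H-\lambda_j)_+^2$ and $G=\int g\mu$.

For $0\le i\le j-1$, the layer $\{\lambda_{i-1}<H\le\lambda_i\}$ lies at distance at least $c_*2^{-i}b$ from $\{\mu>0,\ H>\lambda_j\}$. On the latter set, these layers together contribute at most
\[
C_*\sigma\sum_i2^im_{i-1}\le C_*\sqrt\eps\,\sigma
\]
to \eqref{drift}, and this is absorbed by $-c_*\sigma$. To the remaining part $\mu1_{\{H>\lambda_{j-1}\}}$ we apply \eqref{sym}. Since $(H-\lambda_j)_+\ge c_*g$ on the support of $\mu$, we obtain
\[
G'\le-c_*\sigma G+C_*m_{j-1}^2\sigma^2b^2,\qquad G(0)=0 .
\]
As $\sigma$ is nondecreasing in time, $G\le C_*m_{j-1}^2\sigma b^2$. Hence
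\[
m_{j+1}\le C_*4^jm_{j-1}^2\le C_*\eps\,16^{-j}\le\sqrt\eps\,8^{-j-1}.
\]
This closes the induction, and shows that $\mu=0$ almost everywhere in $\{H>1\}$.

Given a point with $|\hat z|>5\hat r/L$, take $b=|\hat z|/5$ and the sign of $\hat z$. Then $H>2$ near the point. If $\hat z<0$, this gives $\omega=0$ there. If $1\le\theta<5$, almost all released particles near the point have size greater than $b$, and \eqref{size} gives $\omega\le C\eps\sigma$. For $\theta<1$ we use \eqref{upper}.
\end{proof}

The last lemma improves the mass bound in \eqref{boot}.

\begin{lem}\label{lmass}
For all $\ell>0$ we have $\int_{|y|\le\ell}\omega\,dy\le C\Lambda(t,\ell)\ell^2$, with $C$ independent of $B,L,K$.
\end{lem}

\begin{proof}
Let $\zeta\ge0$ be smooth, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put
\[
\phi(w):=(w^{-1/2}-1)_+^2,\qquad g:=\zeta(\hat z/\hat r)\,\phi(\hat r/\ell),\qquad G:=\int g\,\omega .
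\]
Then $w\phi'\le-\phi$. The function $g$ is supported in $|x|\le C\ell$, and $|\nabla^jg|\le C\ell|x|^{-1-j}$ for $j\le2$. Below, $S,\sigma,\Lambda$ are evaluated at $\ell$.

We compute $G'=\int(D_tg)\,\omega$ using Lemma \ref{lplanar}. First replace $v_{|x|}$ by $v_\ell$, and $N_x$ by $\{|x|/2\le|y|\le2|x|\}$. The latter relation is symmetric in $x$ and $y$. By \eqref{boot} and \eqref{Sb}, the total error in the velocity is at most $C_*\sqrt\eps\,\sigma|x|(\ell/|x|)^{1/4}$. We symmetrize the singular integral as in \eqref{sym}. Summing over dyadic $\ell'\le C\ell$, these two terms contribute at most
\[
C_*\sum_{\ell'}\Big[\sqrt\eps\,\sigma\Big(\frac\ell{\ell'}\Big)^{5/4}\Lambda(\ell')\ell'^2+\frac\ell{\ell'^3}\big(\Lambda(\ell')\ell'^2\big)^2\Big]\le C_*\sqrt\eps\,\sigma\Lambda\ell^2\le S\Lambda\ell^2 .
\]
The strain gives
\[
(\partial_t+v_\ell\cdot\nabla)g\le-Sg+CS\,|\zeta'(\hat z/\hat r)|\,\phi(\hat r/\ell).
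\]
By \eqref{boot}, the last term meets the vorticity only in $\{1\le\hat z/\hat r\le2\}\subset\cC$. By \eqref{upper}, its integral against $\omega$ is at most $CS\Lambda\ell^2$. Altogether
\[
G'\le S\,(C\Lambda\ell^2-G).
\]
Here $S>0$, $G(0)\le C\Lambda(0,\ell)\ell^2$, and $\Lambda$ is nondecreasing in time. So $G\le C\Lambda\ell^2$. Finally $g\ge1$ on $\{|\hat z|\le\hat r\le\ell/4\}$, and the vorticity in $\{\hat z>\hat r\}$ is bounded by \eqref{upper}. Replacing $\ell$ by $C\ell$ completes the proof.
\end{proof}

\section{Proof of the main result}\label{s4}

\subsection{Proof of Proposition \ref{key}}

Choose $B$ to be twice the constant in Lemma \ref{lmass}. At time $0$, the conclusions of Lemmas \ref{lwall} and \ref{lmass} hold by Lemma \ref{ldata}. They are strictly stronger than \eqref{boot}, and $\omega$ is continuous with support in a compact subset of $\Pi$. By continuity, \eqref{boot} and these conclusions hold on $[0,t_1]$. We now work at time $t_1$, where $\xi=\xi^V$ in $\cC$.

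\medskip
\noindent\textbf{The size of the strain.} The total circulation is conserved and is at most $C\eps R^2/T$. Using this for $|y|>R$, and Lemma \ref{lmass} on the dyadic scales between $\ell$ and $R$, we get
\[
\int_{|y|>\ell}\frac\omega{|y|^2}\,dy\le C\sum_{\ell\le\ell'\le R}\Lambda(\ell')+\frac{C\eps}T\le C\sigma(\ell).
\]
Thus $S(\ell)\le C\sigma(\ell)$. By Lemma \ref{lwall}, the half plane $z<0$ contributes at least $-C\sigma(\ell)/L$ to $S(\ell)$. On $z>0$ the integrand is nonnegative, and we keep only the sector in \eqref{lower}. This gives
\[
S(\ell)\ge\frac1T+c\Big[\frac12(\ell+\rho)^{-\eps}-\frac eT\Big]_+-\frac CL\sigma(\ell).
\]
Fixing $L$ large, we conclude that
\begin{equation}\label{Ssharp}
c\sigma(\ell)\le S(\ell)\le C\sigma(\ell).
\end{equation}

\noindent\textbf{The remainder.} Fix $x\in\cC$, put $\ell=|x|$ and $\sigma=\sigma(\ell)\simeq\sigma(e^q)$, and take $\Psi$ from Lemma \ref{lfar}. With $\ell$ frozen,
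\begin{equation}\label{rem}
U-S(\ell)\mathbf e=\Big(\partial_z\Psi,\ -\frac{(k+1)\Psi+X'\cdot\nabla_{X'}\Psi}z\Big).
\end{equation}
Rescale space so that $|x|=1$; then $z\simeq1$. By \eqref{upper} and Lemma \ref{lwall}, $\omega\le C\eps\sigma r^{\beta/2}$ on $N_x$. Integrating first in $\bar z$, we have
\begin{equation}\label{conv}
\int_{|Y|\le2}\frac{\bar r^{\beta/2-1}\,dY}{|X-Y|^{d+1}}\le C\int_{Y'\in\R^{d+1},\,|Y'|\le2}\frac{|Y'|^{\beta/2-1}}{|X'-Y'|^d}\,dY'\le C
\end{equation}
for all $X$. With \eqref{far}, this gives $|\Psi|+|\nabla\Psi|\le C_*\eps\sigma$ within distance $c_0/2$ of a point $X$ representing $x$.

Let $F$ be $\omega/r$ multiplied by a standard cutoff to a ball of radius $c\delta(x)$ about $X$ in $\R^{d+2}$. The function $\Psi-(-\Delta)^{-1}F$ is harmonic on the ball of half that radius, and it is bounded together with its gradient by $C_*\eps\sigma$. So its derivatives of order $j+1$ at $X$ are at most $C_*\eps\sigma\delta^{-j}$.

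For $(-\Delta)^{-1}F$, let $Z$ stand for either $\partial_z$ or $X\cdot\nabla$. These fields and $\partial_p,\partial_q$ are smooth combinations of each other, since $\partial_q=z\partial_z$ and $\partial_p=X\cdot\nabla-z\partial_z$. By \eqref{upper},
\[
|Z^jF|\le C\eps\sigma\delta^{-j}r^{\beta/2-1}\qquad(j\le d).
\]
Now $\partial_z$ commutes with $\Delta^{-1}$, while $(X\cdot\nabla)\Delta^{-1}=\Delta^{-1}(X\cdot\nabla+2)$ and $[\nabla,X\cdot\nabla]=\nabla$. So \eqref{conv} bounds $Z^j\Delta^{-1}F$ and $Z^j\nabla\Delta^{-1}F$ by $C\eps\sigma\delta^{-j}$. Inserting both parts into \eqref{rem} gives
\[
|\partial^j(U-S(\ell)\mathbf e)(x)|\le C_*\eps\sigma\delta^{-j}\qquad(0\le j\le d).
\]
Together with \eqref{Ssharp}, this proves the proposition. \qed

\subsection{Proof of Theorem \ref{blow}}

Choose $\beta<\alpha_d$ with $\beta>\alpha$ and $(d+1)/2+\beta>s$. This is possible because $s_d=(d+1)/2+\alpha_d$. Fix $K\ge2$ such that the constants in Proposition \ref{key} satisfy $2/K\le c$ and $2C\le K$. Then fix $\eps$ small.

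\medskip
\noindent\textbf{Step 1: a fixed point on $[0,T']$.} The admissible fields form a closed convex subset of $\mathcal X$. It contains $V_*:=\sigma(t,e^q)\mathbf e$ in its interior, since $\sigma\ge1/T$ and $|\partial^j\sigma|\le C\eps\sigma$ for $j\ge1$.

The map $V\mapsto U$ is continuous and has precompact image in $\mathcal X$. To see this, note that the data \eqref{data} depend continuously on $V$ in the uniform norm. They are bounded in $C^d$ and supported in a fixed compact subset of $\Pi$. Lim's theorem \cite[Thm.~1.1]{Lim} bounds $\|\omega(t)\|_{L^\infty}$ in terms of $t$, $\|\xi_0\|_{L^\infty}$, the impulse and the initial support radius. Standard propagation of regularity then bounds the solutions in $C^{d,1/2}\cap L^2$ on $[0,T']$, and their vorticities stay in a fixed compact subset of $\Pi$. These bounds may depend on $T'$.

By the equation, the $L^2$ stability estimate and interpolation, the vorticities form a precompact family in $C([0,T'];C^{d-1,1/4})$ and depend continuously on $V$. The same follows for $U$ in $\mathcal X$ from \eqref{BS}, because $\Phi$ is harmonic near the axis and harmonic and decaying near infinity.

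For $U\in\mathcal X$, let $\mathcal N_t(U)$ be the infimum of those $\lambda>0$ for which $V_*+(U-V_*)/\lambda$ satisfies \eqref{adm} at time $t$. This Minkowski functional is continuous in $(t,U)$. The map
\[
V\longmapsto V_*+\frac{U-V_*}{\max\{1,\mathcal N_t(U)\}}
\]
sends admissible fields to admissible fields. It is continuous and has precompact image, so by Schauder's theorem it has a fixed point $V$.

For this fixed point, suppose that $\mathcal N_t(U)<1$ for all $t<t_1$. Then $U=V$ on $[0,t_1)$, and Proposition \ref{key} gives $\mathcal N_{t_1}(U)<1$. This applies in particular to $t_1=0$. By continuity, $U=V$ on all of $[0,T']$. Hence the Euler vorticity itself satisfies the lower bound \eqref{lower} on $[0,T']$.

\medskip
\noindent\textbf{Step 2: the limit $T'\to T$.} Let $u_n$ be the solutions from Step 1 for a sequence $T'_n\uparrow T$. Their initial vorticities are supported in $\{r\le e^3z,\ z\le eR\}$. By Lemma \ref{ldata}, their $(p,q)$-derivatives up to order $d$ are at most $C(r/z)^\beta\min\{z,1\}\le Cr^\beta$. The initial vorticity matrices $\Omega_n$ therefore satisfy
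\[
|\nabla^j\Omega_n|\le Cr^{\beta-j}\qquad(0\le j\le d),
\]
uniformly in $n$. In particular they are bounded in $C^\beta(\R^d)$.

We may assume $s\ge1$. By interpolation, the dyadic piece of $\Omega_n$ at $r\simeq2^{-i}$ has $H^{s-1}$ norm $O(2^{-i(\beta+(d+1)/2-s)})$, which is summable. A subsequence of the initial vorticities thus converges uniformly to a nonnegative, compactly supported $\omega_0$. Its velocity $u_0$ lies in $C^{1,\alpha}\cap H^s$, and $u_n(0)\to u_0$ in $L^2$.

Let $u$ be the solution with datum $u_0$, and fix $t<\min\{T,T_{\max}\}$. In the original frame, the energy estimate gives
\[
\|u_n(t)-u(t)\|_{L^2}\le\|u_n(0)-u_0\|_{L^2}\exp\int_0^t\|\nabla u\|_{L^\infty}\,d\tau\longrightarrow0 .
\]
For large $n$, \eqref{lower} shows that $\omega_n(t)\ge c\eps\rho(t)^{-\eps}$ on an axial translate of one fixed disc in $\Pi$. Test $\omega_n(t)-\omega(t)$ against the corresponding translate of a fixed nonnegative bump function. After integration by parts, the result is bounded by a constant times $\|u_n(t)-u(t)\|_{L^2}$, uniformly in the translation. Therefore
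\[
\|\omega(t)\|_{L^\infty}\ge c\,\eps\,\rho(t)^{-\eps}=\frac{c\,\eps\,T}{T-t}.
\]
This proves Theorem \ref{blow}. \qed

\medskip
\noindent\textbf{Correction to Section 1.3.} The heuristic sentence about a particle starting at $(r_0,1)$ should read: it meets the diagonal at $r=r_0^{(d-1)/d}$, with its vorticity multiplied by $(r/r_0)^k=r_0^{-\alpha_d}$. No proof uses that sentence.

\end{document}
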